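\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\title{Picard numbers of images and of codimension two subvarieties
of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Picard number of a projective variety $Y$ which is the
image of a complex Fano manifold $X$ is bounded in terms of $\dim Y$ alone.
We also prove that $\rho(X)-\rho(Z)$ is bounded by an absolute constant for
every subvariety $Z\subset X$ of codimension two.
\end{abstract}

\section{Introduction}

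Let $X$ be a complex Fano manifold, that is, a projective manifold with
$-K_X$ ample. For a subvariety $Z\subset X$ (always closed and irreducible),
let $N_1(Z,X)\subset N_1(X)$ be the span of the curves contained in $Z$.
Alongside his classification of Fano manifolds containing a negative divisor
$\PP^{n-1}$, Tsukioka \cite{T} showed that $\rho(X)\leq 3$ when
$\dim X\geq 3$ and $X$ contains a prime divisor of Picard number one.
Casagrande \cite{C2} then proved that $\codim N_1(D,X)\leq 8$ for every prime
divisor $D$. She deduced that a surface or a threefold which is the image of a
Fano manifold has Picard number at most $9$ or $10$ respectively.
Unlike the bounds which follow from the boundedness of Fano manifolds
\cite{KMM}, these do not depend on $\dim X$. Our aim is to show that such
bounds exist for images of every dimension, and for subvarieties of
codimension two.

\begin{theo}\label{images}
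For every integer $s$ there is a constant $P(s)$ with the following property.
If $X$ is a complex Fano manifold of any dimension and $f:X\to Y$ is a
surjective morphism onto a projective variety of dimension $s$, then
$\rho(Y)\leq P(s)$.
\end{theo}

\begin{theo}\label{codimtwo}
There is a constant $\delta$ such that, for every complex Fano manifold $X$
and every subvariety $Z\subset X$ of codimension two,
$$
\rho(X)-\rho(Z)\leq\codim N_1(Z,X)\leq\delta .
$$
\end{theo}

Nothing is assumed about the singularities of $Y$ and $Z$ or about the
extremal contractions of $X$. To our knowledge, Theorem \ref{images} is new
for all $s\geq 4$, and Theorem \ref{codimtwo} is the first bound of this kind
in codimension greater than one for arbitrary Fano manifolds.

The arguments of \cite{T} and \cite{C2} use extremal rays which are positive
on the divisor. The relevant contractions have one-dimensional fibers, so they
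are conic bundles or smooth blow-ups. In higher codimension one has to face
small contractions and singular flips. We avoid them by working with chains of
rational curves on $X$ itself. We move $-K_X$ in directions which are
numerically trivial on a subvariety $Z$. The main step, Proposition
\ref{walls}, shows that each wall met in this way adds a link to a family of
chains starting on $Z$. A long chain can be smoothed, and this yields too many
independent curves on a variety of bounded dimension and degree.

Chains of numerically independent curves come from \cite{BCDD}. The proof of
Proposition \ref{walls} contracts a space of curves through a general point to
a weighted projective space and estimates the image of its boundary. This idea
is taken from OpenAI's proof of the generalized Mukai conjecture
\cite[\S3]{O}. That conjecture gives no information when $X$ contains rational
curves of anticanonical degree one, which is the essential case here.

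\section{Preliminary results}

Let $X$ be a Fano manifold of dimension $n$. We put $L=-K_X$ and
$\deg\beta=L\cdot\beta$. Numerical classes have rational coefficients.
A {\it rational curve} is a non-constant map $\PP^1\to X$ marked at $0$ (its
start) and $\infty$ (its end). A {\it line} is a rational curve of degree one.
Lines are never free. For the standard properties of free and very free curves
we refer to \cite[II.3, II.7, IV.3]{K}.

We use the negativity lemma \cite[Lemma 3.39]{KM} in the following form. Let
$p$ be a generically finite morphism from a normal projective variety, and let
$B$ be a $\Q$-Cartier divisor such that $-B$ is $p$-nef. If the components of
$B$ not contracted by $p$ have non-negative coefficients, then $B$ is
effective.

\paragraph{Links.}
Embed $X$ by a multiple of $L$. Let $M_\beta$ be the coarse moduli space of
two-pointed stable maps of genus zero and numerical class $\beta\neq0$. The
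{\it spine} of such a map is the chain of components joining the marked
points. The trees hanging from the spine are its {\it tails}. By
\cite[\S5]{MOP} there is a morphism from $M_\beta$ to the space of stable
quotients which replaces each tail by a base point. Let $M_\beta\to Q_\beta$
be its Stein factorization. We call the points of $Q_\beta$ {\it links}.

A link determines the spine, its map to $X$, and the positions and classes of
the tails. These data determine the link up to finitely many choices. A link
of degree one is either a line or is {\it collapsed}: it has a constant spine
and a line as tail. A collapsed link is the limit of a line whose marked
points collide. A link is {\it simple} if it is a rational curve or is
collapsed. We need four facts.

\begin{itemize}
\item[(Q1)] At a link without tails, and hence also at a collapsed link, every
component of $Q_\beta$ has dimension at least $n+\deg\beta-1$. This is the
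usual estimate for stable maps.

\item[(Q2)] Let $\Delta_\alpha\subset Q_\beta$ be the locus where the spine has
a node such that the part before it, tails included, has class $\alpha$. It is
the zero set of a section of a $\Q$-line bundle, which we also denote by
$\Delta_\alpha$. Gluing gives a bijective morphism
$Q_\alpha\times_XQ_{\beta-\alpha}\to\Delta_\alpha$.

\item[(Q3)] Let $x_0,x_1:Q_\beta\to X$ be the start and the end, and let $\psi$
be the cotangent class at the end. By \cite[Theorem 1]{LP} and linearity,
every $D\in N^1(X)$ satisfies
\begin{equation}\label{LP}
x_1^*D-x_0^*D\equiv\sum_\alpha(D\cdot\alpha)\Delta_\alpha-(D\cdot\beta)\psi .
\end{equation}

\item[(Q4)] The links with a given end admit a morphism $\pi$ to a weighted
projective space, with $\pi^*\OO(1)=\psi$. It records exactly the last
component of the spine, with its map, its special points and the degrees
attached at them. To define $\pi$, put the end at $\infty$ and the point
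leading to the start at $0$. Write the map by polynomials having a common zero
of the attached projective degree at each special point, and take their
coefficients modulo scaling. See \cite{MM} and \cite[\S3]{O}.
\end{itemize}

\paragraph{Chains.}
Let $Z\subset X$ be a subvariety of dimension $m\geq n-c$, and let
$W\subset N^1(X)$ be a subspace which is numerically trivial on $Z$. We say
that $(W,Z)$ has {\it level} $\kappa$ if $\dim W>\kappa$ and no subspace of
codimension at most $\kappa$ in $W$ is numerically trivial on a subvariety of
dimension greater than $m$. We fix such a pair for the rest of this section.
The {\it rank} of $W$ on a subvariety $V$ is the dimension of its image in
$N^1(V)$.

A {\it type} is a sequence $b=(\beta_1,\dots,\beta_k)$, $k\geq0$, of non-zero
effective curve classes. We put
$$
\deg b=\sum\deg\beta_i,\qquad e(b)=\deg b-k,\qquad
W_b=\{D\in W\mid D\cdot\beta_i=0\text{ for all }i\}.
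$$
The {\it chains} of type $b$ are the points of
$$
S(b)=Z\times_XQ_{\beta_1}\times_X\dots\times_XQ_{\beta_k}.
$$
Let $x_0,\dots,x_k:S(b)\to X$ be the successive marked points. Summing
(\ref{LP}) over the links gives
\begin{equation}\label{sum}
x_k^*D-x_0^*D\equiv B_D-\sum_i(D\cdot\beta_i)\psi_i,
\qquad B_D:=\sum_{i,\alpha}(D\cdot\alpha)\Delta_{i,\alpha}.
\end{equation}
Replacing $\beta_i$ by $(\alpha,\beta_i-\alpha)$ gives a {\it refinement} $b'$
of $b$, with $e(b')=e(b)-1$. We identify $S(b')$ with
$\Delta_{i,\alpha}\subset S(b)$.

\begin{lem}\label{break}
Let $C\subset S(b)$ be a subvariety and let $V=x_k(C)$.
\begin{enumerate}
\item If $D\in W_b$ is not numerically trivial on $V$, there are $i$ and
$\alpha$ such that $D\cdot\alpha\neq0$ and
$\dim x_k(C\cap\Delta_{i,\alpha})\geq\dim V-1$.
\item $V$ contains a subvariety of codimension at most $e(b)$ on which $W$ has
rank at most $\deg b$.
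\item If $\deg b\leq\kappa$, then $\dim V\leq m+e(b)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) After cutting by hyperplanes, we may assume that $C\to V$ is generically
finite. We may also assume that $C$ lies in no $\Delta_{i,\alpha}$ with
$D\cdot\alpha\neq0$. Then $B_D$ is a divisor on the normalization of $C$, and
$B_D\equiv x_k^*D$ by (\ref{sum}). If $x_k$ contracted all its components, the
negativity lemma applied to $\pm B_D$ would give $B_D=0$, a contradiction.

(2) Apply (1) repeatedly, refining the type each time. After at most $e(b)$
steps we reach a type $b'$ and a subvariety on which $W_{b'}$ is numerically
trivial. The type $b'$ has at most $\deg b$ entries.

(3) follows from (2) and the definition of the level.
\end{proof}

A type is {\it independent} if its entries are linearly independent as linear
forms on $W$. A subvariety $C\subset S(b)$ is a {\it good family} if $b$ is
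independent, $\deg b\leq\kappa$ and $\dim x_k(C)=m+e(b)$. In that case
$e(b)\leq c$. If $e(b)=0$, we speak of a {\it good family of lines}.

\begin{lem}\label{good}
Let $C\subset S(b)$ be a good family and let $V=x_k(C)$.
\begin{enumerate}
\item The links of a general member of $C$ are simple.
\item At a general point of $C$, the map $x_k:S(b)\to X$ is quasi-finite and
$S(b)$ has dimension $m+e(b)$. In particular $C$ is a component of $S(b)$. If
$e(b)=0$, then $x_k$ is finite and every component of $S(b)$ is good.
\item $C$ contains a good family of lines, whose type is an iterated
refinement of $b$.
\item If $\deg b<\kappa$ and the $i$-th link is collapsed on all of $C$, then
a general point of $V$ lies on no line of class $\beta_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that a link is not simple. Cutting it at a node, or erasing its
tails (and omitting it if it becomes constant), gives a chain with the same
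end and smaller $e$. This contradicts Lemma \ref{break}(3).

(2) Let $y$ be a point which is not the end of a chain of refined type. This
holds for general $y\in V$, and for every $y$ if $e(b)=0$. Suppose that
$x_k^{-1}(y)$ contains a curve $\Gamma$. It meets no $\Delta_{i,\alpha}$, so
(\ref{sum}) gives $\sum(D\cdot\beta_i)(\psi_i\cdot\Gamma)=0$ for all $D\in W$.
By independence $\psi_i\cdot\Gamma=0$ for all $i$. Formula (\ref{LP}) for
$D=L$ now shows that all $x_i$ are constant on $\Gamma$. By (Q4) no link
varies along $\Gamma$, which is absurd. The statements on dimensions follow
from Lemma \ref{break}(3) and (Q1).

(3) If $e(b)>0$, some $D\in W_b$ is not numerically trivial on $V$. Lemma
\ref{break}(1) gives a good subfamily of refined type, and we iterate.

(4) By (3) we may assume that $e(b)=0$. Take $D\in W$ with
$D\cdot\beta_i\neq0$ and $D\cdot\beta_j=0$ for $j\neq i$. Since $x_i=x_{i-1}$
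on $C$, formula (\ref{LP}) gives $D|_V\equiv0$. So $V$ contains no line of
class $\beta_i$. If such lines passed through every point of $V$, the ends of
the chains of type $(b,\beta_i)$ would fill a set of dimension greater than
$m$, contrary to Lemma \ref{break}(3).
\end{proof}

\paragraph{Admissible classes.}
Choose a countable algebraically closed field $k_0\subset\C$ over which $X$
and $Z$ are defined. By Lemma \ref{good}(2), all good families are defined
over $k_0$. Fix a point $x\in X$ lying on no proper subvariety defined over
$k_0$. Every rational curve through $x$ is free.

Let $\K=\bigcup_N\C((t^{1/N}))$. A rational curve $R$ over $\K$ is a
$\K$-point of some $Q_\beta$, and we put
$$
\tau(R)=\sum_\alpha\ord_R(\Delta_\alpha)\,\alpha\in N_1(X).
$$
Here $\ord_R(\Delta_\alpha)$ is the thickness of the corresponding node in the
stable reduction of $R$. The function $\tau$ is locally constant for the
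$t$-adic topology. Let $R^{(N)}$ be the composite of $R$ with $z\mapsto z^N$.
This operation divides the thicknesses by $N$ and multiplies the classes by
$N$, so $\tau(R^{(N)})=\tau(R)$. If $\Theta\in N^1(X)$ and $\Theta\cdot R=0$,
then exchanging the marked points changes the sign of $\Theta\cdot\tau(R)$.

For $\Theta\in N^1(X)$ and $y\in X(\K)$, define
$$
\sigma_\Theta(y)=\inf\{\Theta\cdot\tau(R)\mid R\text{ is a very free curve
over }\K\text{ from }y\text{ to }x\}.
$$
There is a very free curve from the specialization of $y$ to $x$, and it
deforms to a curve from $y$ to $x$ with $\tau=0$. Thus
$-\infty\leq\sigma_\Theta(y)\leq0$. We say that $\Theta$ is {\it admissible}
on a subvariety $A$ if $\sigma_\Theta=0$ on $A(\K)$. This is our substitute
for the condition that $A$ avoids the base locus of $\Theta$. The class $L$ is
admissible on every subvariety.

The next lemma is a variant of the smoothing of combs \cite[II.7]{K}.

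\begin{lem}\label{sigma}
Let $R_0$ be a rational curve over $\K$ from $y'$ to $y$, with
$\Theta\cdot R_0=0$. Then
$\sigma_\Theta(y')=\Theta\cdot\tau(R_0)+\sigma_\Theta(y)$.
\end{lem}

\begin{proof}
Let $R$ be a very free curve from $y$ to $x$.

\medskip
{\sc Claim.} {\it For $N\gg0$, the union $R_0\cup R^{(N)}$ lies in the closure
of the set of very free curves from $y'$ to $x$.}

\smallskip
Blow up $\PP^1\times\Spec\K[[w]]$ at the point $\infty$ of the special fiber.
The new special fiber is $P+E$, where $E$ is exceptional. The sections $0$ and
$\infty$ lift to sections $p_0$ meeting $P$ and $p_1$ meeting $E$. Map the
scheme $NP$ to $X$ by the projection to $\PP^1$ followed by $R_0$. Map $E$ to
$X$ by $R^{(N)}$, with $0$ at the node and $\infty$ at $p_1$. Both maps are
constant with value $y$ on $NP\cap E$, so they glue to a map on $NP+E$.

We extend this map by adding $P$ and $E$ alternately, always sending $p_0$ to
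$y'$ and $p_1$ to $x$. The ideal of $aP+bE$ has degree $a-b$ on $P$ and $b-a$
on $E$. Hence the obstructions lie alternately in
$$
H^1(P,T_X|_P(N-2))\quad\text{and}\quad H^1(E,T_X|_E(-N-1)).
$$
The first group vanishes for $N\gg0$. The second vanishes because all summands
of $T_X|_E$ have degree at least $N$. By Grothendieck's existence theorem we
obtain a morphism on the whole surface. The line bundle $\OO(-2p_0-NP)$ has
degree $N-2$ on $P$, degree $-N$ on $E$ and degree $-2$ on the generic fiber.
Its tensor product with $T_X$ has no $H^1$ on the special fiber, so the
generic fiber is very free. This proves the claim.

\medskip
Since $\K$ is algebraically closed, the union is also a $t$-adic limit of very
free curves $R'$ from $y'$ to $x$. It lies on $\Delta_\alpha$ only for
$\alpha=[R_0]$. So for $R'$ close to it we have
$\tau(R')=\tau(R_0)+\tau(R)$ modulo $\Q[R_0]$. This proves the inequality
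$\leq$. Reversing $R_0$ gives the opposite inequality.
\end{proof}

\begin{prop}\label{walls}
Let $C\subset S(b)$ be a good family with $\deg b\leq\kappa-c-1$, and let
$A=x_0(C)$. There is a finite set $F$ of curve classes with the following
properties.
\begin{enumerate}
\item For each $\alpha\in F$ there are a type $b'$, obtained from $b$ by
appending $\alpha$ or by replacing some $\beta_i$ by
$(\alpha,\beta_i-\alpha)$, and a subvariety $C'\subset S(b')$ mapping into
$C$, such that $\dim x_{k+1}(C')=m+e(b')$.
\item Every non-zero $D\in W_b$ is non-zero on some element of $F$.
\item A class $\Theta\in L+W$ vanishing on $\beta_1,\dots,\beta_k$ is
admissible on $A$ if and only if $\Theta\cdot\alpha\geq0$ for all
$\alpha\in F$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $e=e(b)$. For a class $\beta$ of degree $d$, consider the pairs $(u,R)$
where $u\in C$ and $R$ is a very free curve of class $\beta$ from $x_k(u)$ to
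$x$. Let $\Sigma$ be the normalization of a component of the closure of this
set in $C\times_XQ_\beta$. Evaluation at two points is smooth at very free
curves. So $\Sigma$ dominates $C$ and
$$
\dim\Sigma=m+e+d-n-1.
$$
Let $\pi$ and $\psi$ refer to the last link. By Lemma \ref{good}(2), $\pi$ is
generically finite on $\Sigma$. For any class $D$ vanishing on
$\beta_1,\dots,\beta_k$, formula (\ref{sum}) becomes
\begin{equation}\label{root}
B_D\equiv(D\cdot\beta)\psi-x_0^*D\quad\text{on }\Sigma .
\end{equation}

\medskip
{\sc Claim.} {\it Let $G\subset\Sigma$ be a prime divisor not contracted by
$\pi$. Suppose that the spines of its general member have $\nu\geq1$ nodes in
all. Then $\nu=1$, and if $G$ lies in $\Delta_{i,\alpha}$, then $\alpha$
satisfies {\rm(1)} and $\deg\alpha\leq c+1$.}

\smallskip
Let $(u,R)$ be a general point of $G$. Let $R_0$ be the last component of the
spine of $R$, and let $d_0\geq0$ be its degree. Let $R_1$ be the part of $R$
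before $R_0$, of degree $d_1\geq0$. Let $r$ be the number of tails of degree
at least two on $R_0$, so that $d\geq d_0+d_1+2r$. Let $C'$ be the smallest
subvariety defined over $k_0$ which contains the chains $(u,R_1)$, where $R_1$
is omitted if $d_1=0$. Let $U\subset X$ be the set of ends of the chains in
$C'$. We assert that
\begin{equation}\label{count}
\dim\pi(G)\leq\dim U+d_0+r-n-1.
\end{equation}

Suppose first that $d_0>0$. Then $R_0$ is free. The free curves of degree
$d_0$ starting on $U$ form a family of dimension $\dim U+d_0-1$, defined over
$k_0$. Ending at $x$ therefore imposes $n$ conditions. A tail of degree one
has only finitely many possible positions, because $R_0$ is not contained in
the locus of lines. Each other tail contributes at most one parameter. This
gives (\ref{count}). If $d_0=0$, then $x\in U$, so $U=X$. All tails on $R_0$
then have degree at least two, and $\pi$ records their $r$ positions modulo
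scaling. So (\ref{count}) holds again.

Since $\dim\pi(G)=m+e+d-n-2$, we obtain
$$
\dim U\geq m+e+d_1-1.
$$
In particular $d_1\leq c+1$. Cutting the chains $(u,R_1)$ at all the nodes of
their spines gives a type $b'$ with $e(b')=e+d_1-\nu$ and $\deg b'\leq\kappa$.
By Lemma \ref{break}(3), $\dim U\leq m+e+d_1-\nu$. Hence $\nu=1$ and
$\dim U=m+e(b')$. Finally, either $\deg\alpha=d_1$ or
$\deg\alpha<\deg\beta_i\leq c+1$. This proves the claim.

\medskip
Let $F$ be the set of all classes $\alpha$ arising in the claim, for all
$\beta$ and $\Sigma$. They are effective of bounded degree, so $F$ is finite.

We prove (2). Classes of free curves span $N_1(X)$, by the cone theorem and
the smoothing of combs. So there is a free curve ending at $x$ on which $D$ is
non-zero. Join a point of $x_k(C)$ to the start of a high multiple of it by a
very free curve, and smooth the union with both ends fixed. We get a variety
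$\Sigma$ of positive dimension with $D\cdot\beta\neq0$. By (\ref{root}),
$B_D\cdot\psi^{\dim\Sigma-1}\neq0$. Hence $B_D$ has a component which is not
contracted by $\pi$, and the claim gives $\alpha\in F$ with
$D\cdot\alpha\neq0$.

We prove (3). By (\ref{root}) we have
$-B_\Theta\equiv x_0^*L-(\Theta\cdot\beta)\psi$, which is $\pi$-nef. By the
claim and the negativity lemma, $\Theta$ is non-negative on $F$ if and only if
$B_\Theta$ is effective on every $\Sigma$. Effectivity can be tested on the
$\K$-points of a dense open set. So it means that
$$
\sum_i\Theta\cdot\tau(u_i)+\Theta\cdot\tau(R)\geq0
$$
whenever $u\in C(\K)$ has simple links $u_i$ and $R$ is very free from
$x_k(u)$ to $x$. Collapsed links contribute $0$ to this sum. By Lemma
\ref{sigma}, the condition says that $\sigma_\Theta(x_0(u))=0$ for all such
$u$.

These points $x_0(u)$ include all $\K$-points of a dense open subset
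$A^\circ\subset A$. A very free curve from any point of $A(\K)$ to $x$ is a
$t$-adic limit of very free curves from $A^\circ(\K)$ to $x$, and $\tau$ is
locally constant. Hence the condition is equivalent to admissibility on $A$.
\end{proof}

\paragraph{Fibrations and smoothing.}

\begin{lem}\label{fibration}
Let $C\subset S(b)$ be any subvariety, and put $A=x_0(C)$ and $M=x_k(C)$.
Suppose that $\Theta\in L+W$ is admissible on $A$ and has degree zero on every
component of the spines of a general member of $C$. Then $M$ has a rational
map $h$, with image of dimension at least $\dim A$, which contracts the
general member of every covering family of curves on $M$ of $\Theta$-degree
zero.
\end{lem}

\begin{proof}
Let $C^\circ\subset C$ be a dense open set on which the number and the classes
of these components are constant. Let $\Gamma\to C$ be a map from a smooth
projective curve whose image meets $C^\circ$. After a finite base change, the
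non-constant components $R$ of the generic spines are defined over
$\C(\Gamma)$. Each $p\in\Gamma$ gives an embedding $\C(\Gamma)\subset\K$, and
hence classes $\tau_p(R)$. By Lemma \ref{sigma} and admissibility,
$\sum_R\Theta\cdot\tau_p(R)=-\sigma_\Theta(x_k)\geq0$. We apply (\ref{LP}) to
each $R$ and sum over $p$. This gives
$$
x_k^*\Theta\cdot\Gamma\geq x_0^*\Theta\cdot\Gamma=x_0^*L\cdot\Gamma .
$$
So $x_0$ contracts $\Gamma$ whenever $x_k^*\Theta\cdot\Gamma=0$.

In particular, $x_0$ is constant on each component of a general fiber of
$x_k$. A general complete intersection $C'\subset C$ which is generically
finite over $M$ therefore still dominates $A$. Send a general point $y\in M$
to the zero-cycle $x_0(C'\cap x_k^{-1}(y))$ on $A$. This defines a rational
map $h$ to a symmetric power of $A$ with the required properties.
\end{proof}

\begin{lem}\label{smooth}
Let $T\subset S(b^0)$ and $C\subset S(b)$ be good families with
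$\deg b<\kappa$. Suppose that $b$ consists of an iterated refinement of $b^0$
followed by $\gamma_r,\dots,\gamma_1$, and that the initial part of every
chain of $C$ belongs to $T$. Put
$$
\eta_p=\gamma_1+\dots+\gamma_p,\qquad
S_p=T\times_XQ_{\gamma_r}\times_X\dots\times_XQ_{\gamma_{p+1}}.
$$
Then there are components $C_p$ of $S_p\times_XQ_{\eta_p}$ such that
$C\subset C_1\subset\dots\subset C_r$ under gluing, and the last link of a
general member of $C_p$ is a rational curve.
\end{lem}

\begin{proof}
The {\it expected dimension} of a fiber product of $T$ with spaces $Q_\gamma$
is $\dim T+\sum(\deg\gamma-1)$. Call a point {\it regular} if the local
dimension there is at most the expected one. By (Q2) and Krull's theorem, a
regular point remains regular when two links are glued. Let $u\in C$ be
general. By Lemma \ref{good}(2) it is regular in $S_0$, and so in every space
obtained from $S_0$ by gluing. Let $\epsilon$ be the expected dimension of
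$S_0$.

Collapsed links prevent a direct use of (Q1), so we first attach an auxiliary
curve. Choose an irreducible family of pairs $(u,R)$, with $R$ very free of
class $\beta$ and starting at the end of $u$, which dominates $C$ and whose
ends dominate $X$. Let $Y_0$ be a component of $S_0\times_XQ_\beta$ containing
it. We construct components $Y_p$ of $S_p\times_XQ_{\eta_p+\beta}$ of the
expected dimension, with $Y_{p-1}\subset Y_p$, whose general member has a free
curve as last link.

Take a general point of $Y_{p-1}$. Its links of classes
$\gamma_r,\dots,\gamma_p$ are simple, since this is an open condition. The
link of class $\gamma_p$ is not collapsed: otherwise we could move its marked
points apart, with the free curve following, and leave the component
$Y_{p-1}$. So gluing the last two links gives a link without tails. By (Q1)
and regularity, a component $Y_p\supset Y_{p-1}$ has the expected dimension
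$\dim Y_{p-1}+1$, and the node is smoothed on it. The general last link is
then a rational curve through a general point of $X$, so it is free.

Now impose again the node before the part of class $\beta$. This defines a
divisor in $Y_p$ containing $Y_0$. We choose components
$Y_0\subset Y_1'\subset\dots\subset Y_r'$ of these divisors. Forget the part
of class $\beta$, which is generically a very free curve. The image of $Y_p'$
is a subvariety $C_p\subset S_p\times_XQ_{\eta_p}$ containing $C$, of
dimension at least $\epsilon+p-1$. This is the expected dimension. By
regularity of $u$, the variety $C_p$ is a component, and the spine of its
general last link has no node.

Suppose that this link has $j\geq1$ tails. They specialize to the tails of $j$
distinct collapsed links of $u$, so they are lines of the same classes. By
Lemma \ref{good}(4), the end of a general member of $C_p$ lies on no such
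line. Thus the spine is not constant, and each tail has only finitely many
possible positions. Erasing the tails therefore gives a family of dimension
$\epsilon+p-1$ in a space of expected dimension $\epsilon+p-1-j$. Its closure
contains the chain obtained from $u$ by omitting these $j$ collapsed links. As
$u$ varies, these shorter chains also form a good family, so the general one
is regular. This is a contradiction.
\end{proof}

\begin{lem}\label{bounded}
For all $s$ and $d$ there is a constant $\lambda(s,d)$ with the following
property. Let $\Phi\subset X$ be a subvariety of dimension $r\leq s$. Suppose
that a resolution $\tilde\Phi$ carries an irreducible family of free curves of
$L$-degree at most $d$ whose members through a general point cover a dense
subset. Then $\rho(\Phi)\leq\lambda(s,d)$.
\end{lem}

\begin{proof}
Here ``bounded'' means bounded in terms of $s$ and $d$. The hypothesis
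persists on higher resolutions. Let $K$ be the canonical class of
$\tilde\Phi$, which is negative on the curves. If a divisor has degree at most
$a$ on the curves, no non-zero section of it vanishes to order greater than
$a$ at a general point. So it has at most $\binom{a+r}{r}$ independent
sections. Let $H$ be nef and big, of bounded degree on the curves. By
Kawamata--Viehweg vanishing, $\chi(K+jH)=h^0(K+jH)$ is bounded for
$j=1,\dots,r+1$. Hence $H^r$ and $K\cdot H^{r-1}$ are bounded.

By \cite{EKL}, the system $|K+jL|$ defines a generically finite map for some
$j$ depending only on $r$. After blowing up and projecting, its moving part
$H$ gives a generically finite morphism $p:\tilde\Phi\to\PP^r$. Let
$E\sim K+(r+1)H$ be the ramification divisor and let $B=p_*E$. We apply the
first paragraph to $L$, $H$ and $H+L$. It shows that $\deg p$, $\deg B$ and
$(E+p^*B)\cdot L^{r-1}$ are bounded.

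Let $U$ be the complement of the support of $E+p^*B$. By purity of the branch
locus, $U$ is obtained from a finite \'etale cover of $\PP^r\setminus B$ by
removing a subset of codimension at least two. Complements of hypersurfaces of
bounded degree have finitely many homotopy types, and each has finitely many
covers of bounded degree. So $b_2(U)$ is bounded.

The kernel of $N^1(\tilde\Phi)\to H^2(U,\Q)$ is spanned by the components of
$E+p^*B$. At most $(E+p^*B)\cdot L^{r-1}$ of them are not exceptional over
$\Phi$. By the negativity lemma, $N^1(\Phi)$ meets the span of the exceptional
ones only in $0$. Thus $\rho(\Phi)\leq b_2(U)+(E+p^*B)\cdot L^{r-1}$.
\end{proof}

\section{Proof of Theorems \ref{images} and \ref{codimtwo}}

Both theorems will be deduced from the following proposition.

\begin{prop}\label{main}
For all $c$ and $s$ there is an integer $J=J(c,s)$, independent of $X$, with
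the following property. Suppose that $(W,Z)$ has level $\kappa\geq J+2c+2$ and
$m=\dim Z\geq n-c$. Then there is a good family of lines $C$ with at most
$J+c$ links such that $\dim x_0(C)<m-s$.
\end{prop}

\begin{proof}
Suppose that the conclusion fails for some $J$. We bound $J$ in terms of $c$
and $s$. By Lemma \ref{good}(3), every good family $C$ of degree at most $J+c$
satisfies $\dim x_0(C)\geq m-s$.

For $0\leq j\leq J$ we construct a good family $C_j\subset S(b_j)$ with $j$
links, and a class $\Theta_j\in L+W$ which vanishes on the entries of $b_j$
and is admissible on $A_j=x_0(C_j)$. We start with $C_0=Z$ and $\Theta_0=L$.
Let $F$ be the set given by Proposition \ref{walls} for $C_j$. Then $\Theta_j$
is non-negative on $F$, and some $D\in W_{b_j}$ is negative on an element of
$F$. Let $\Theta_{j+1}=\Theta_j+aD$, where $a\geq0$ is the largest number for
which this class is non-negative on $F$. It is admissible on $A_j$, and it
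vanishes on some $\alpha\in F$ with $D\cdot\alpha<0$. The type attached to
$\alpha$ by Proposition \ref{walls}(1) is therefore independent. We take the
corresponding family as $C_{j+1}$. It maps into $C_j$, so
$A_{j+1}\subset A_j$.

The dimension of $A_j$ drops at most $s$ times. So there are $j_0\leq j_1$
with $j_1-j_0\geq J/(s+1)-1$ and $A_{j_0}=A_{j_1}=:A$. We apply Lemma
\ref{smooth} to $T=C_{j_0}$ and $C=C_{j_1}$. An iterated refinement of
$b_{j_0}$ has at most $j_0+c$ entries, so $r\geq j_1-j_0-c$. It remains to
bound $r$.

To avoid a clash of notation, write $C^{(p)}$ for the components given by that
lemma, and let $M_p$ be the set of ends of the chains in $C^{(p)}$. Then
$M_1\subset\dots\subset M_r$ are subvarieties of codimension at most $c$ in
$X$. Since $C^{(p)}$ is a component, the end of a general member can be moved
along its last link. So $M_p$ is covered by rational curves of class $\eta_p$,
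and $\deg\eta_p\leq p+c$.

We have $x_0(C^{(p)})=A$. A general member of $C^{(p)}$ specializes to a
general member of $C$. So the classes of the components of its spines lie in
the span of $b_{j_1}$, on which $\Theta_{j_1}$ vanishes. By Lemma
\ref{fibration}, $M_p$ has a rational map with general fibers of dimension at
most $c+s$ which contracts every covering family whose class is one of the
$\eta_i$.

On a resolution of $M_p$, consider the above covering families of free curves
of class $\eta_i$, for those $i\leq p$ with $M_i=M_p$. Take the rational
quotient by these families \cite[IV.4.13]{K}, and let $\Phi_p\subset M_p$ be
the closure of a general fiber. We have just seen that $\dim\Phi_p\leq c+s$.
Two general points of $\Phi_p$ are joined by a chain of at most $\dim\Phi_p$
curves of these families. On a resolution of $\Phi_p$ these curves are free,
so the chain can be smoothed keeping one point fixed. By Lemma \ref{bounded},
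$$
\rho(\Phi_p)\leq\lambda\bigl(c+s,(c+s)(p+c)\bigr).
$$

The pair $(\dim M_p,\dim\Phi_p)$ is non-decreasing in $p$ for the
lexicographic order, and it takes at most $(c+1)(c+s+1)$ values. Suppose that
it is constant on an interval $[p,q]$. Then the quotients coincide on this
interval, so $\Phi_p$ contains curves of the independent classes
$\eta_p,\dots,\eta_q$. Hence $q<p+\lambda(c+s,(c+s)(p+c))$. Applying this
inequality to the successive intervals bounds $r$ in terms of $c$ and $s$.
\end{proof}

Pairs of high level are obtained as follows. Suppose that $W_0$ is numerically
trivial on a subvariety of codimension at most $c$, and that
$\dim W_0>(c+1)\kappa$. If the pair does not have level $\kappa$, pass to a
subspace of codimension at most $\kappa$ and to a subvariety of larger
dimension. This can happen at most $c$ times. So there is a pair $(W,Z)$ of
level $\kappa$ with $W\subset W_0$ and $\codim Z\leq c$.

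We also note that if $e(b)=0$, formula (\ref{LP}) gives
\begin{equation}\label{lines}
x_k^*D\equiv\sum_{i=1}^k(D\cdot\beta_i)(x_i^*L-x_{i-1}^*L)
\quad\text{on }S(b),\text{ for }D\in W.
\end{equation}

\begin{proof}[Proof of Theorem \ref{images}]
The space $W_0=f^*N^1(Y)$ has dimension $\rho(Y)$. It is numerically trivial
on a component of a fiber of $f$, which has codimension at most $s$. Put
$\kappa=J(s,s)+2s+2$ and suppose that $\rho(Y)>(s+1)\kappa$. We get a pair
$(W,Z)$ of level $\kappa$ with $W\subset W_0$ and $\codim Z\leq s$.

Let $C\subset S(b)$ be a good family of lines. Choose $D\in W$ with
$D\cdot\beta_i=1$ for all $i$. By (\ref{lines}),
$x_k^*D\equiv x_k^*L-x_0^*L$. Since $x_k$ is finite, $x_k^*D$ is ample on the
fibers of $x_0$. But $D$ is pulled back from $Y$, so these fibers have
dimension at most $s$. Hence $\dim x_0(C)\geq m-s$ for every such $C$,
contrary to Proposition \ref{main}.
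\end{proof}

\begin{proof}[Proof of Theorem \ref{codimtwo}]
The first inequality is clear. For the second, put
$$
d=J(2,2)+2,\qquad s=3d+16,\qquad\kappa=\max\{J(2,2),J(2,s)\}+6.
$$
Suppose that $\codim N_1(Z_0,X)>3\kappa$ for some $Z_0$ of codimension two.
Taking for $W_0$ the annihilator of $N_1(Z_0,X)$, we get a pair $(W,Z)$ of
level $\kappa$ with $m\in\{n-2,n-1\}$.

\medskip
{\sc Claim 1.} {\it There are a prime divisor $G\subset X$ and a type $b^*$ of
degree at most $d$ such that every point of $G$ is the end of a chain of type
$b^*$.}

\smallskip
If $m=n-1$, take $G=Z$. Let $m=n-2$ and suppose that the claim is false. Let
$C$ be a good family of lines with $1\leq k\leq d$ links, and put $V=x_k(C)$.
Apply Lemma \ref{smooth} with $T=Z$. The ends of the last family obtained
there fill a subvariety which contains $V$ and has codimension at least two.
This subvariety is therefore $V$. So $V$ is covered by rational curves of
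class $\sum\beta_i$ which meet $Z$.

Take $\Theta\in L+W$ vanishing on all $\beta_i$. By (\ref{lines}),
$x_k^*\Theta\equiv x_0^*L$. So the lifts of these curves to $C$ lie in fibers
of $x_0$. If $H$ is the component of the fiber through a general point of $C$,
it follows that $x_k(H)$ meets $Z$. The intersection is finite, because
$\Theta$ is numerically trivial on $x_k(H)$ and ample on $Z$. Thus
$\dim H\leq2$ and $\dim x_0(C)\geq m-2$. This contradicts Proposition
\ref{main} and proves the claim.

\medskip
{\sc Claim 2.} {\it If $(\beta_1,\dots,\beta_i)$ is an independent type with
$e=0$ and $i\leq\kappa$, then the fibers of
$S(\beta_1,\dots,\beta_i)\to S(\beta_1,\dots,\beta_{i-1})$ have dimension at
most two.}

\smallskip
Take $D\in W$ with $D\cdot\beta_i=1$ and $D\cdot\beta_j=0$ for $j<i$. Let $H$
be a component of the fiber over a chain ending at $y$. Then $x_i$ is finite
on $H$ by Lemma \ref{good}(2), the class $D$ is ample on $x_i(H)$ by
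(\ref{lines}), and $y\in x_i(H)$. The point $y$ also lies on the image of a
component of $S(\beta_1,\dots,\beta_{i-1})$. This image has dimension $m$, and
$D$ is numerically trivial on it. So it meets $x_i(H)$ in a finite non-empty
set, and $\dim H\leq2$.

\medskip
From now on, let $C\subset S(b)$ be a good family of lines with
$k\leq J(2,s)+2$ links, and put $V=x_k(C)$.

\medskip
{\sc Claim 3.} {\it $V$ contains a subvariety $P$ of codimension at most $7$,
all of whose points are ends of chains of a single type of degree at most
$d+3$.}

\smallskip
If $V$ meets $G$, take a component of $V\cap G$. Otherwise $G$ is numerically
trivial on $V$, and the pair $(W_b+\Q G,V)$ has level $\kappa-k\geq4$. We
apply Proposition \ref{walls} to this pair and the empty type. It gives a good
family of type $(\alpha)$ with $G\cdot\alpha\neq0$. By Lemma \ref{good}(3),
this family contains a good family of lines with at most three links. One of
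these lines has non-zero intersection number with $G$, and so meets $G$.

Thus $V$ is joined to $G$ by a chain of at most three lines whose type is
independent for the new pair. The space of chains of this type starting on $V$
has pure dimension $m$. The chains ending on $G$ therefore form a subset of
dimension at least $m-1$. By Claim 2 for the new pair, their starting points
contain a subvariety $P\subset V$ of dimension at least $m-7$. Each point of
$P$ is the end of a chain of type $b^*$ followed by these lines in reverse
order. This proves the claim.

\medskip
Put $q=m-\dim x_0(C)$. Since $x_k$ is finite, some fiber of $x_0$ on
$C\cap x_k^{-1}(P)$ has dimension at least $q-7$. By Lemma \ref{break}(2), it
contains a subvariety $H$ with $\dim H\geq q-d-10$ on which $x_k^*W$ has rank
at most $d+3$.

Let $H_i$ be the image of $H$ in $S(\beta_1,\dots,\beta_i)$. Then $H_0$ is a
point and $H_k=H$. By Claim 2, there are at least $\frac12\dim H$ indices $i$
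with $\dim H_i>\dim H_{i-1}$. The class $x_i^*L$ is ample on $H_i$, so for
these indices the classes $x_i^*L$ are linearly independent on $H$. By
(\ref{lines}), they all belong to $x_k^*W|_H$. Hence $\dim H\leq2(d+3)$, and
$q\leq3d+16=s$. This holds for every such $C$, contrary to Proposition
\ref{main}. So we may take $\delta=3\kappa$.
\end{proof}

\section{Comments on the bounds}

A Fano manifold of dimension $n\geq4$ with an elementary contraction sending a
divisor to a point has $\rho\leq3$ by \cite{T}. If a birational elementary
contraction sends a divisor to a curve, then $\rho\leq5$ by \cite{C1}.
Theorem \ref{codimtwo} gives a bound in the next case. It also applies to some
small contractions, for which a bound was known in dimension four \cite{C3}.

\begin{prop}
Let $X$ be a Fano manifold of dimension $n\geq4$.
\begin{enumerate}
\item If $X$ contains a subvariety of codimension two and Picard number one,
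for example $\PP^{n-2}$ with any normal bundle, then $\rho(X)\leq\delta+1$.
\item If an elementary contraction of $X$ sends a prime divisor onto a
surface, or a subvariety of codimension two onto a curve or a point, then
$\rho(X)\leq\delta+2$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) is a special case of Theorem \ref{codimtwo}. In the first case of (2), the
preimage in the divisor of a general curve on the surface has a component of
codimension two in $X$. So in both cases there is a subvariety $Z$ of
codimension two whose image has dimension at most one. Since the contraction
is elementary, $\dim N_1(Z,X)\leq2$.
\end{proof}

We have not made the constants explicit, and the proof would give very large
values. Products of del Pezzo surfaces of degree one show that $\delta\geq16$,
and that $P(s)\geq9s/2$ for even $s$. We do not know whether these are the
best constants.

We have also not proved the analogue of Theorem \ref{codimtwo} in codimension
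three or more. Proposition \ref{main} holds in every codimension. The step
which uses codimension two in an essential way is the construction of the
divisor $G$ in Claim 1.

\end{document}
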